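\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title[Separating invariants of matrices]
{Separating invariants of matrices and Cayley--Hamilton type theorems for words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the least degree $\beta$ in which invariants separate the closed conjugation orbits of tuples of matrices of size $n$. For $n \geq 3$ and in characteristic different from $2$, we prove
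$$
3n-3 \leq \beta \leq \tfrac{8}{\sqrt{7}}\,n-2, \qquad \tfrac{8}{\sqrt{7}} = 3.0237\ldots.
$$
The lower bound is the exact value for $n \leq 18$. The upper bound holds in every characteristic.

We also determine the length of a product of $k \geq 3$ matrix algebras of size $n$. It is equal to $(k+1)n-2$. The same formula for $k=1$ is Paz's conjecture.

The upper bounds come from a gap theorem for the growth of semisimple algebras, which is proved with Hankel matrices over the generic division algebra.
\end{abstract}
\maketitle

\section*{Introduction}

In this article, we ask how long the words in several matrices must be in order to distinguish these matrices up to conjugation, and in order to span the algebra that they generate. We work over an algebraically closed field $F$.

For one matrix $X$ of size $n$ with anticommuting entries, in characteristic zero, the invariants are generated by $\tr(X), \tr(X^3), \ldots, \tr(X^{2n-1})$. Moreover $X$ satisfies a Cayley--Hamilton type relation of degree $2n-1$, which refines the Amitsur--Levitzki theorem (see Itoh \cite{I}, and also \cite{BPS}). These are statements on the alternating functions of several ordinary matrices. Without the alternating condition, the degree needed for generators is quadratic in $n$. It is at least $n(n+1)/2$ by Kuzmin and at most $n^2$ by Razmyslov (see \cite{DF}; Goel \cite{G} recently obtained $n^2-2$ for $n \geq 3$). We will see that the degree needed for separating orbits is linear, and we determine its slope to within one percent.

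\subsection{}
Let $GL_n$ act on $\Mat_n(F)^d$ by simultaneous conjugation. We denote by $\beta(n,d)$ the least integer with the following property: whenever two points are distinguished by a polynomial invariant, they are distinguished by one of degree at most $\beta(n,d)$. In characteristic zero, this is the word length up to which traces must be compared in order to decide whether two semisimple tuples are conjugate.

Our main result is the following estimate for $n \geq 3$, $d \geq 2$ and $\operatorname{char} F \ne 2$ (Theorem~\ref{thm:sep}):
\begin{equation}\label{eq:main}
3n-3 \;\leq\; \beta(n,d) \;\leq\; \frac{8}{\sqrt{7}}\,n-2 \;<\; 3.024\,n.
\end{equation}
Moreover we have $\beta(n,d) = 3n-3$ for $3 \leq n \leq 18$.

Derksen and Makam \cite{DM} gave an upper bound of order $n \log n$ in characteristic zero, using a theorem of Shitov \cite{Sh}. A related problem, going back to Specht \cite{Sp} and Pearcy \cite{Pe}, is to bound the length of the words whose traces decide unitary similarity (see Sprung \cite{Spr} for recent work). The upper bound in (\ref{eq:main}) applies to this problem too.

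\subsection{}
The \emph{length} $\ell(A)$ of a finite-dimensional unital algebra $A$ is the least integer such that, for every generating set, the words of length at most $\ell(A)$ span $A$. A bound for the length is a Cayley--Hamilton type theorem for words: every longer word is a linear combination of shorter ones. We prove the following formula (Theorem~\ref{thm:length}):
\begin{equation}\label{eq:length}
\ell(\Mat_n(F)^k) = (k+1)n-2 \qquad (k \geq 3).
\end{equation}
In other words, on $k$ inequivalent irreducible tuples of size $n$, any prescribed values are interpolated by a noncommutative polynomial of degree at most $(k+1)n-2$, and this degree is optimal.

For $k=1$, the formula (\ref{eq:length}) is the conjecture of Paz \cite{Paz}. Pappacena \cite{Pa} proved a bound $O(n^{3/2})$, and Shitov \cite{Sh} proved $2n\log_2 n+4n-4$, which was improved in a lower order term in \cite{Spr}. We do not prove Paz's conjecture. In the case $k=1$, our argument gives the bound $\sqrt{14/3}\,n-2$.

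\subsection{}
Let $h_j$ be the increase in the dimension of the span of words when the length goes from $j-1$ to $j$. The bounds $3n-2$ and $(k+1)n-2$ would follow if the graph of $h_j$ lay above a trapezoid of height $n$. Our gap theorem (Theorem~\ref{thm:gap}) says that, if the graph falls below this trapezoid anywhere, then $h_i \geq i+1$ on a long initial interval.

The proof uses several known ideas. Counting independent subwords is the method of \cite{Paz} and \cite{Pa}, and the inequality $h_i \geq i+1$ comes from Bergman's gap theorem \cite{KL}. The construction of a module from a Hankel matrix whose rank stops growing belongs to realization theory and to the theory of flat extensions (\cite{F}, \cite{CF}). Division algebras were used to control the ranks of linear pencils by Ivanyos, Qiao and Subrahmanyam \cite{IQS}. The irreducibility of the determinant of a generic pencil is due to Helton, Klep and Vol\v{c}i\v{c} \cite{HKV}.

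\section{Gap theorem for semisimple algebras}\label{sec:gap}

Let $\cF = F\langle x_1,\ldots,x_d \rangle$ be the free algebra. We denote the length of a word $w$ by $|w|$. For a quotient $B$ of $\cF$, let $L_i(B)$ be the span in $B$ of the words of length at most $i$, including the empty word $1$. We put
$$
h_i(B) = \dim L_i(B) - \dim L_{i-1}(B), \qquad L_{-1}(B) = 0.
$$

Let $V_1,\ldots,V_s$ be pairwise nonisomorphic irreducible left $\cF$-modules of finite dimensions $n_1 \geq \cdots \geq n_s$. By the density theorem,
$$
A = \End(V_1) \times \cdots \times \End(V_s)
$$
is a quotient of $\cF$. We use the same letter for an element of $\cF$ and its image in $A$, and we put
$$
V = V_1, \qquad \nu = n_1, \qquad L_i = L_i(A), \qquad h_i = h_i(A).
$$
Fix a linear form $\varphi$ on $A$ which is nonzero on the factor $\End(V)$. Let $N$ be the least length of a word on which $\varphi$ is nonzero. Then $\varphi(L_{N-1}) = 0$. We have $h_i \geq 1$ for $0 \leq i \leq N$, because $L_i = L_{i-1}$ implies $L_{i-1} = A$.

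\begin{theorem}\label{thm:gap}\sl
Assume that $N+2 \geq 2\nu$ and $\dim A \leq \nu(N+2-\nu)$. If $\rho = h_j$ satisfies $\rho \leq \min(j,\, N-j,\, \nu-1)$ for some $j$, then we have
$$
h_i \geq i+1 \qquad \text{for } 0 \leq i \leq N+2-2\rho.
$$
\end{theorem}

The bound for $\dim A$ is the area of the trapezoid mentioned above. Namely, for $N+2 \geq 2\nu$, we have
\begin{equation}\label{eq:trapezoid}
\sum_{j=0}^{N} \min(j+1,\, N-j+1,\, \nu) = \nu(N+2-\nu).
\end{equation}

We deduce the theorem from three propositions. In the first two, we only assume that $\rho = h_j \leq \min(j, N-j)$ for some fixed $j$.

Let $K$ be an extension field of $F$, and $D \subset \Mat_r(K)$ a division $F$-subalgebra. By a \emph{module of rank $R$}, we mean an $R$-dimensional right vector space over such a $D$, on which $\cF$ acts from the right by $D$-linear maps.

\begin{proposition}\label{prop:model}\sl
There is a module $E$ of rank $R$ with $1 \leq R \leq \rho$, which is annihilated by every $f \in \cF$ such that $f=0$ in $A$ and $\deg f \leq N+2-\rho-R$.
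\end{proposition}

\begin{proposition}\label{prop:quotient}\sl
For the module $E$ constructed in the proof of Proposition~{\rm\ref{prop:model}}, assume that
$$
\dim A < \nu(N+2-\rho) + R(N+2-\nu-R).
$$
Then every element of $\cF$ that annihilates $E$ also annihilates $V$.
\end{proposition}

\begin{proposition}\label{prop:curve}\sl
Let $E$ be a module of rank $R$, and put $B = \cF/\operatorname{Ann} E$. If $h_i(B) \leq i$ for some $i \geq 1$, then every finite-dimensional irreducible $B$-module has dimension at most $R$.
\end{proposition}

\begin{proof}[Proof of Theorem~{\sl\ref{thm:gap}}]
Take $E$ as in Proposition~\ref{prop:model}, and put $B = \cF/\operatorname{Ann} E$. Since $R \leq \rho < \nu$, Proposition~\ref{prop:quotient} applies, so that $V$ is a $B$-module. Suppose that $h_i \leq i$ for some $1 \leq i \leq N+2-2\rho$. All relations of $A$ of degree at most $i$ hold in $B$, and hence $h_i(B) \leq h_i \leq i$. Then Proposition~\ref{prop:curve} gives $\nu \leq R$, a contradiction.
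\end{proof}

Propositions~\ref{prop:model} and \ref{prop:quotient} are proved in the next two sections. For Proposition~\ref{prop:curve}, we use the following classical theorems.
\begin{itemize}
\item (Bergman; see \cite[Lemma 2.4 and Theorem 2.5]{KL}) If $h_i(B) \leq i$ for one $i \geq 1$, then the sequence $h_0(B), h_1(B), \ldots$ is bounded.
\item (Posner, Rowen; see \cite{DF}) If we invert the nonzero central elements of a prime algebra with a polynomial identity, we obtain a finite-dimensional central simple algebra over the fraction field of the center.
\item (Tsen; see \cite{GS}) Over a field of transcendence degree at most $1$ over $F$, every finite-dimensional central simple algebra is a matrix algebra.
\item (Amitsur--Levitzki \cite{AL}) The least degree of a standard identity of matrices of size $q$ over a field is $2q$.
\end{itemize}

\begin{proof}[Proof of Proposition~{\sl\ref{prop:curve}}]
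Let $U$ be a finite-dimensional irreducible $B$-module. Take a composition series of $E$ by $\cF$-stable $D$-subspaces. The annihilators of the factors are prime ideals, and their product in a suitable order is zero in $B$. Thus one of them annihilates $U$. Replacing $E$ by this factor, we may assume that $B$ is prime.

The algebra $B$ satisfies a polynomial identity, because its opposite embeds in $\Mat_{rR}(K)$. By Bergman's theorem it has at most linear growth, so that it contains no polynomial algebra in two variables. Hence the fraction field $Z$ of its center has transcendence degree at most $1$. By the theorems of Posner--Rowen and Tsen, the central localization of $B$ is $\Mat_q(Z)$ for some $q$.

Since $\End(U)$ is a quotient of $B$, the Amitsur--Levitzki theorem gives $\dim U \leq q$. Multiplying a nilpotent Jordan block by a central denominator, we find $b \in B$ with $b^{q-1} \ne 0$ and $b^q = 0$. A nilpotent operator on an $R$-dimensional vector space over $D$ has zero $R$th power. Thus $q \leq R$.
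\end{proof}

\section{Hankel matrices over the generic division algebra}\label{sec:hankel}

\subsection{The generic pencil}
Fix an integer $r > \dim A$. Let $Z_0,\ldots,Z_d$ be matrices of size $r$ with independent commuting variables as entries, and let $K$ be the field of rational functions in these entries. By a theorem of Amitsur (see \cite{DF}), there is a division $F$-subalgebra $D \subset \Mat_r(K)$ containing $Z_0,\ldots,Z_d$. With $x_0 = 1$, we put
$$
Y = \sum_{a=0}^{d} x_a \otimes Z_a \in A \otimes D.
$$
Let $Y_i$ be the operator given by $Y$ on $V_i \otimes K^r$, and put $\Delta_i = \det Y_i$ and $\Delta = \Delta_1$. The polynomial $\Delta_i$ is homogeneous of degree $n_i r$, and it takes the value $1$ at $(Z_0,\ldots,Z_d) = (1,0,\ldots,0)$. In particular $Y$ is not a zero divisor, and hence it is invertible in $A \otimes D$.

We include a proof of the next lemma, since we need it in every characteristic (compare \cite{HKV}). The \emph{support} of $\kappa = \sum_l \kappa_l \otimes e_l \in V \otimes F^r$ means the span of $\kappa_1,\ldots,\kappa_r$ in $V$.

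\begin{lemma}\label{lem:pencil}\sl
The polynomial $\Delta$ is irreducible, and does not divide $\Delta_i$ for $i \geq 2$. At a general point of the hypersurface $\Delta = 0$, the kernels of $Y_1$ and of its transpose are one-dimensional, and their generators have supports $V$ and $V^*$.
\end{lemma}

\begin{proof}
Put $M = (d+1)r^2$. We consider the pairs consisting of a point of $\Mat_r(F)^{d+1}$ and a line $F\kappa$ in the kernel of $Y_1$ at this point. The lines whose support $U$ has dimension $c$ form a variety of dimension $c(\nu+r-c)-1$. For a fixed line, the equation $Y_1\kappa = 0$ imposes exactly $r \dim(L_1U)$ independent linear conditions.

When $c < \nu$, we have $\dim L_1U \geq c+1$ by irreducibility. Thus these pairs form a set of dimension at most
$$
M - r(c+1) + c(\nu+r-c) - 1 = M-1-r+c(\nu-c) < M-1.
$$
The pairs with $c = \nu$ form a vector bundle over an open subset of a projective space, and its total dimension is $M-1$. Every component of the hypersurface has dimension $M-1$. Hence the hypersurface is irreducible, and at its general point the kernel is a single line with support $V$. The same argument applies to the transpose.

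At such a point the adjugate of $Y_1$ is $\kappa\lambda$, where $\kappa$ and $\lambda$ generate the two kernels. The partial derivatives of $\Delta$ with respect to the entries of $Z_0$ are the numbers $\lambda_{l'}(\kappa_l)$. They are not all zero, so that $\Delta$ is not a proper power. Thus $\Delta$ is irreducible.

Finally suppose that $\Delta$ divides $\Delta_i$. Then $n_i = \nu$ and $\Delta_i = \Delta$. For a word $w = x_{a_1}\cdots x_{a_c}$ with $1 \leq c \leq r$, we can specialize $Y$ to
$$
1 + t\,x_{a_1} \otimes E_{12} + x_{a_2} \otimes E_{23} + \cdots + x_{a_c} \otimes E_{c1}
$$
(to $1 + t\,x_{a_1} \otimes E_{11}$ when $c=1$), where the $E_{ll'}$ are matrix units. Its determinant is $\det(1-(-1)^c tw)$. Hence $w$ has the same trace on $V$ and $V_i$. These words and $1$ span $A$, so that $i=1$.
\end{proof}

Let $\cO \subset K$ be the localization of the polynomial ring at the prime ideal $(\Delta)$. This is a discrete valuation ring. We denote its valuation by $\val$ and its residue field by $\Bbbk$. We put $W = V^* \otimes \Bbbk$. This is a right $\cF$-module, and its only $\cF$-stable $\Bbbk$-subspaces are $0$ and $W$.

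The following function of $w \in \cF$ plays the main role:
$$
g(w) = (\varphi \otimes 1)\bigl(Y^{-1}(w \otimes 1)\bigr) \in D \subset \Mat_r(K).
$$
It is $F$-linear, and it depends only on the image of $w$ in $A$.

\begin{lemma}\label{lem:residue}\sl
The entries of $\Delta g(w)$ belong to $\cO$. There are an $\cO$-linear surjection $\pi \colon \cO^r \to W$ and a nonzero $\Bbbk$-linear map $\theta \colon W \to \Bbbk^r$ such that
$$
\Delta g(w) u \equiv \theta(\pi(u)w) \pmod{\Delta}
$$
for all $w \in \cF$ and $u \in \cO^r$. In particular $g(1) \ne 0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pencil}, the element $\Delta Y^{-1}$ has coefficients in $\cO$. Its reduction vanishes in the factors $i \geq 2$. In the first factor it is $\sum_{l,l'} \kappa_l\lambda_{l'} \otimes E_{ll'}$, where the $\kappa_l$ span $V \otimes \Bbbk$ and the $\lambda_l$ span $W$. On $\End(V)$ we have $\varphi(b) = \tr(Cb)$ with $C \ne 0$. It suffices to put $\pi(u) = \sum_l u_l\lambda_l$ and $\theta(\omega) = (\omega(C\kappa_l))_{1 \leq l \leq r}$.
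\end{proof}

\subsection{Construction of the module}
Let $H(a,b)$ be the matrix over $D$ with entries $g(ww')$. Its columns are indexed by the words $w$ with $|w| \leq a$, and its rows by the words $w'$ with $|w'| \leq b$. We denote by $R(a,b)$ the dimension of the right $D$-span of its columns. Since $g(1) \ne 0$, we have $R(a,b) \geq 1$ for $a,b \geq 0$.

\begin{lemma}\label{lem:rank}\sl
We have $R(j,N-j) \leq h_j$ for $0 \leq j \leq N$.
\end{lemma}

\begin{proof}
The column space is the image of the right $D$-linear map
$$
L_j \otimes D \ni \xi \mapsto \bigl((\varphi \otimes 1)(Y^{-1}\xi\,(w' \otimes 1))\bigr)_{|w'| \leq N-j}.
$$
This map vanishes on $Y(L_{j-1} \otimes D)$, because $\varphi(L_{N-1}) = 0$. This subspace of $L_j \otimes D$ has dimension $\dim L_{j-1}$ over $D$.
\end{proof}

Now let $\rho = h_j \leq \min(j,N-j)$.

\begin{lemma}\label{lem:realization}\sl
There are a module $E$ of rank $R$ with $1 \leq R \leq \rho$, a vector $e \in E$, and a $D$-linear form $\tau$ on $E$ such that
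\begin{equation}\label{eq:realization}
g(w) = \tau(ew) \qquad \text{for } |w| \leq N-\rho+R.
\end{equation}
Moreover the vectors $ew$ span $E$, and the forms $v \mapsto \tau(vw)$ span its dual, where $w$ runs over all words.
\end{lemma}

\begin{proof}
We consider the pairs $(a,b)$ with $0 \leq a \leq j$, $0 \leq b \leq N-j$ and
$$
R(a,b) \leq \rho - (N-a-b).
$$
By Lemma~\ref{lem:rank}, $(j,N-j)$ is such a pair. Choose one with $a+b$ minimal, and put $R = R(a,b)$. Then $1 \leq R \leq \rho$ and $a+b \geq N-\rho+R$. Since $N-a-b \leq \rho-1$, we have $a,b \geq 1$. By minimality,
$$
R(a-1,b) = R(a,b-1) = R.
$$

Let $E$ be the column space of $H(a,b)$, and let $c(w)$ be the column indexed by $w$. The first equality says that the $c(w)$ with $|w| < a$ span $E$. The second says that $v \in E$ is determined by its coordinates $v_{w'}$ with $|w'| < b$.

For a letter $x$ and $v \in E$, we define $vx \in E$ by
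$$
(vx)_{w'} = v_{xw'} \qquad (|w'| < b).
$$
There is at most one such vector. It exists for $v = c(w)$ with $|w| < a$, namely $c(wx)$, and hence for all $v$. This defines a right action of $\cF$ by $D$-linear maps.

Put $e = c(1)$ and $\tau(v) = v_1$. By induction we have $ew = c(w)$ for $|w| \leq a$, and $\tau(vw') = v_{w'}$ for $|w'| \leq b$. All the assertions follow from this.
\end{proof}

Let $E_i$ be the $D$-span of the $ew$ with $|w| \leq i$. The chain $E_0 \subset E_1 \subset \cdots$ increases strictly until it reaches $E$. We fix a basis $ew_1,\ldots,ew_R$ of $E$ by choosing words in order of length. In the same way, we fix words $w'_1,\ldots,w'_R$ such that the forms $v \mapsto \tau(vw'_l)$ are a basis of the dual. Then
\begin{equation}\label{eq:short}
|w_i| \leq i-1, \qquad |w'_i| \leq i-1 \qquad (1 \leq i \leq R).
\end{equation}

\begin{proof}[Proof of Proposition~{\sl\ref{prop:model}}]
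Let $f = 0$ in $A$ and $\deg f \leq N+2-\rho-R$. By (\ref{eq:realization}) and (\ref{eq:short}), we have $\tau(ew_i f w'_l) = g(w_i f w'_l) = 0$ for all $i$ and $l$. Thus $Ef = 0$.
\end{proof}

\section{Reduction along the determinantal hypersurface}\label{sec:reduction}

In this section, we prove Proposition~\ref{prop:quotient} by obtaining $W$ as a quotient of a stable $\cO$-lattice. The matrix
$$
H = \bigl(g(w_iw'_l)\bigr)_{1 \leq l,i \leq R}
$$
is invertible over $D$. We regard it as a matrix of size $rR$ over $K$, and put
$$
\mu = \nu + \val(\det H).
$$

\begin{lemma}\label{lem:degree}\sl
We have
$$
0 \leq \nu\mu \leq \dim A - R(N+1) + \sum_{i=1}^R (|w_i|+|w'_i|) \leq \dim A - R(N+2-R).
$$
\end{lemma}

\begin{proof}
Let $\mathcal{Y}$ be the matrix of left multiplication by $Y$ on $A \otimes K^r$. Its determinant is $\prod_i \Delta_i^{n_i}$, which has valuation $\nu$ by Lemma~\ref{lem:pencil}. We can write $H = Q\mathcal{Y}^{-1}Q'$ with matrices $Q$ and $Q'$ over $F$. Thus
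$$
P = \det\mathcal{Y} \cdot \det H = \pm\det\begin{pmatrix} \mathcal{Y} & Q' \\ Q & 0 \end{pmatrix}
$$
is a nonzero homogeneous polynomial of degree $r(\dim A - R)$, and $\val P = \mu$. In particular $\mu \geq 0$.

Let $\ord$ be the valuation of $K$ given by the lowest degree in the entries of $Z_1,\ldots,Z_d$. We have $\ord \Delta_i = 0$. From the expansion
$$
Y^{-1} = \sum_{c \geq 0} \Bigl(-\sum_{a=1}^d x_a \otimes Z_0^{-1}Z_a\Bigr)^{c}\,(1 \otimes Z_0^{-1})
$$
and $\varphi(L_{N-1}) = 0$, every entry of $g(w)$ has order at least $N-|w|$. Hence
$$
\ord P \geq r\sum_{i=1}^R (N-|w_i|-|w'_i|).
$$
The polynomial $P/\Delta^{\mu}$ has the same order as $P$, and this order is at most its degree $r(\dim A - R - \nu\mu)$. This gives the second inequality. The third follows from (\ref{eq:short}).
\end{proof}

Put $E_K = E \otimes_D K^r$. This is a $K$-vector space of dimension $rR$ with a right action of $\cF$, and $\tau$ extends to a map $E_K \to K^r$. For $i \geq 0$, let $M_i$ be the $\cO$-submodule of $E_K \oplus W$ generated by the elements
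$$
(ew \otimes u,\; \pi(u)w) \qquad (|w| \leq i,\ u \in \cO^r).
$$
Then $M_{i+1} = M_i + \sum_a M_i x_a$. By Lemma~\ref{lem:residue}, (\ref{eq:realization}) and (\ref{eq:short}), every $(v,\omega) \in M_{N-\rho+1}$ satisfies
\begin{equation}\label{eq:congruence}
\Delta\tau(vw'_l) \in \cO^r, \qquad \Delta\tau(vw'_l) \equiv \theta(\omega w'_l) \pmod{\Delta} \qquad (1 \leq l \leq R).
\end{equation}
Note that $R-1 < N-\rho+1$, since $R \leq \rho \leq N/2$.

\begin{lemma}\label{lem:colength}\sl
The $\cO$-module $M_{N-\rho+1}/M_{R-1}$ has length at most $\mu$.
\end{lemma}

\begin{proof}
We identify $E_K$ with $K^{rR}$ by $v \mapsto (\tau(vw'_l))_l$. Let $M^+$ be the module of all pairs $(v,\omega)$ satisfying (\ref{eq:congruence}). It contains $\cO^{rR} \oplus 0$, with quotient $W$ of length $\nu$.

Let $M^- \subset M_{R-1}$ be generated by the elements $(ew_i \otimes u, \pi(u)w_i)$. This module is free of rank $rR$, and $\Delta M^- = \Delta H\cO^{rR} \oplus 0$. Thus $M^+/\Delta M^-$ has length $\nu + rR + \val(\det H)$, while $M^-/\Delta M^-$ has length $rR$. Hence $M^+/M^-$ has length $\mu$. The assertion follows from
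$M^- \subset M_{R-1} \subset M_{N-\rho+1} \subset M^+$.
\end{proof}

\begin{proof}[Proof of Proposition~{\sl\ref{prop:quotient}}]
Suppose that all the inclusions in
$$
M_{R-1} \subset M_R \subset \cdots \subset M_{N-\rho+1}
$$
are strict. Then $\mu \geq N+2-\rho-R$ by Lemma~\ref{lem:colength}, and Lemma~\ref{lem:degree} gives
$$
\dim A \geq \nu(N+2-\rho-R) + R(N+2-R).
$$
This contradicts the assumption. Thus $M_i = M_{i+1}$ for some $i \leq N-\rho$, and this module $M$ is $\cF$-stable.

We look at $T = \{\omega \in W \mid (0,\omega) \in M\}$. This is an $\cF$-stable $\Bbbk$-subspace of $W$. By (\ref{eq:congruence}) for $w'_1 = 1$, we have $\theta(T) = 0$. Hence $T \ne W$, and so $T = 0$.

Now let $f$ annihilate $E$. For $u \in \cO^r$, the module $M$ contains $(e \otimes u, \pi(u))f = (0,\pi(u)f)$. Thus $\pi(u)f = 0$. Since $\pi$ is surjective, $f$ annihilates $W$, and hence $V$.
\end{proof}

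This completes the proof of Theorem~\ref{thm:gap}.

\section{Cayley--Hamilton type theorem for words}\label{sec:length}

\begin{theorem}\label{thm:length}\sl
For $n \geq 2$ and $k \geq 1$, we have
$$
(k+1)n-2 \;\leq\; \ell(\Mat_n(F)^k) \;\leq\; \max\bigl(k+1,\sqrt{14k/3}\,\bigr)\,n-2.
$$
In particular $\ell(\Mat_n(F)^k) = (k+1)n-2$ for $k \geq 3$.
\end{theorem}

\begin{proof}
We begin with the lower bound. For $t \ne 0$, define operators $x$ and $y$ on $F^n$ by
$$
xe_1 = 0, \qquad ye_1 = te_n, \qquad xe_i = e_{i-1}, \qquad ye_i = 0 \qquad (i \geq 2).
$$
This pair is irreducible, and $\tr(x^{n-1}y) = t$. Thus $k$ distinct values of $t$ give a generating pair of $\Mat_n(F)^k$.

We look at the $2k$ entries in the positions $(1,n-1)$ and $(2,n)$. A word can have a nonzero entry there only when its length is congruent to $n-2$ modulo $n$. For each such length there are at most two such words, and for the length $n-2$ there is only $x^{n-2}$. Hence at most $2k-1$ words of length less than $(k+1)n-2$ contribute, and they cannot span these $2k$ coordinates.

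For the upper bound, take generators of $A = \Mat_n(F)^k$, and let $N$ be the least integer with $L_N = A$. Choose $\varphi \ne 0$ vanishing on $L_{N-1}$, and order the factors so that $\varphi$ is nonzero on the first. Assume that $N+2 > (k+1)n$. We have to show
\begin{equation}\label{eq:3/14}
\dim A \geq \tfrac{3}{14}(N+2)^2.
\end{equation}

We have $\sum_j h_j = \dim A < n(N+2-n)$. By (\ref{eq:trapezoid}), there is $j$ with $h_j \leq \min(j,N-j,n-1)$. Choose it so that $\rho = h_j$ is minimal. Then
$$
h_i \geq \min(i+1,\,N-i+1,\,\rho) \qquad (0 \leq i \leq N).
$$
Put $m = N+2-2\rho$. When $m < \rho$, we have $(N+2)/3 < \rho < (N+2)/2$, and (\ref{eq:trapezoid}) gives $\dim A \geq \rho(N+2-\rho) \geq \frac{2}{9}(N+2)^2$. When $m \geq \rho$, Theorem~\ref{thm:gap} gives
\begin{align*}
\dim A &\geq \sum_{i=0}^{m}(i+1) + \sum_{i=1}^{2\rho-2}\min(i,\rho)
= \frac{m^2+3\rho^2+3(m-\rho)+2}{2} \\
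&\geq \frac{m^2+3\rho^2}{2} = \frac{3(m+2\rho)^2+(2m-3\rho)^2}{14}.
\end{align*}
Thus (\ref{eq:3/14}) holds in both cases. Finally $14k/3 \leq (k+1)^2$ for $k \geq 3$.
\end{proof}

\section{Separating invariants}\label{sec:sep}

\begin{theorem}\label{thm:sep}\sl
Let $n \geq 3$ and $d \geq 2$.
\begin{enumerate}
\item If $\operatorname{char} F \ne 2$, then $\beta(n,d) \geq 3n-3$.
\item In every characteristic, $\beta(n,d) \leq 8n/\sqrt{7}-2$.
\item In every characteristic, $\beta(n,d) \leq 3n-3$ when $n \leq 18$.
\end{enumerate}
\end{theorem}

We denote by $\sigma_q(w)$ the coefficient of $t^q$ in $\det(1+tw)$. For a word $w$, this is a homogeneous invariant of degree $q|w|$. By a theorem of Donkin \cite{Do}, these functions generate the algebra of invariants.

\subsection{The lower bound}
Take distinct $t_1,\ldots,t_n \in F$, and put
$$
c_i = \prod_{l \ne i}(t_i-t_l)^{-1}, \qquad
X_1 = \operatorname{diag}(t_1,\ldots,t_n), \qquad
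X_2 = \bigl(c_i(t_i-t_l)\bigr)_{1 \leq i,l \leq n}.
$$
Theorem~\ref{thm:sep}~(1) is a consequence of the following proposition, where we pad the pairs with zero matrices if $d > 2$.

\begin{proposition}\label{prop:lower}\sl
All invariants of degree less than $3n-3$ agree on $(X_1,X_2)$ and $(X_1,-X_2)$. When $\operatorname{char} F \ne 2$, a trace of degree $3n-3$ distinguishes them.
\end{proposition}

\begin{proof}
By Lagrange interpolation, $\sum_i c_it_i^a$ is $0$ for $0 \leq a \leq n-2$ and is $1$ for $a = n-1$. For $w = X_1^{a_1}X_2 \cdots X_1^{a_b}X_2$, we have
$$
\tr(w) = \sum_{i_1,\ldots,i_b} c_{i_1}\cdots c_{i_b}\,P(t_{i_1},\ldots,t_{i_b}), \qquad
P(z_1,\ldots,z_b) = \prod_{l=1}^b z_l^{a_l}(z_l-z_{l+1}),
$$
where $z_{b+1} = z_1$. Only the monomials of $P$ divisible by $(z_1\cdots z_b)^{n-1}$ contribute. Since $P$ is homogeneous of degree $|w|$, the trace vanishes when $|w| < b(n-1)$. It also vanishes when $b=1$, because then $P=0$.

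Thus every word of length less than $3n-3$ and of odd degree in $X_2$ has trace zero. Hence the traces of all words of length less than $3n-3$ agree on the two pairs. In characteristic zero, Newton's formulas show that $\sigma_q(w)$ agrees for $q|w| < 3n-3$. These equalities are identities in the ring $\mathbb{Z}[t_i,(t_i-t_l)^{-1}]$, so that they hold in every characteristic. This proves the first assertion.

For $b=3$ and $(a_1,a_2,a_3) = (n-3,n-2,n-1)$, the trace is the coefficient of $z_1^2z_2$ in $(z_1-z_2)(z_2-z_3)(z_3-z_1)$. It is $-1$ on the first pair and $1$ on the second.
\end{proof}

\subsection{The upper bound}
We return to the notation of Section~\ref{sec:gap}.

\begin{proposition}\label{prop:trace}\sl
Let $n$ be an integer with $\nu \leq n$ and $\sum_i n_i \leq 2n$. Let $\varphi = \sum_i c_i\tr_{V_i}$ with all $c_i \ne 0$, and assume that $N+2 \geq 3n$. Then one of the following holds{\rm :}
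\begin{enumerate}
\item[(a)] $N+2 = 3n$, $A = \Mat_n(F)^2$, and $h_j = \min(j+1,n)$ for $j \leq N/2$.
\item[(b)] There is an integer $\rho$ with $1 \leq \rho < n$ such that $m = N+2-2\rho$ satisfies
$$
m^2 - m\rho + 2\rho^2 + 3(m-\rho) + 2 \leq 2n^2.
$$
\end{enumerate}
In both cases $N+2 \leq 8n/\sqrt{7}$.
\end{proposition}

\begin{proof}
The bilinear form $(a,b) \mapsto \varphi(ab)$ on $A$ is nondegenerate, and $L_i$ is orthogonal to $L_{N-1-i}$. Thus $\dim L_i + \dim L_{N-1-i} \leq \dim A$. Taking $i = \lfloor N/2 \rfloor$, we obtain
\begin{equation}\label{eq:mirror}
\sum_{j=0}^N h_{\min(j,N-j)} \leq \dim A \leq 2n\nu \leq \nu(3n-\nu) \leq \nu(N+2-\nu).
\end{equation}
If $h_j \geq \min(j+1,\nu)$ for all $j \leq N/2$, then equality holds throughout by (\ref{eq:trapezoid}). This gives (a).

Otherwise, choose $j \leq N/2$ with $h_j \leq \min(j,\nu-1)$ and with $\rho = h_j$ minimal. Then $h_i \geq \min(i+1,\rho)$ for $i \leq N/2$. By Theorem~\ref{thm:gap}, we have $h_i \geq i+1$ for $i \leq m$. In particular $m < j \leq N/2$. Moreover $m > \rho$, because $N+2 \geq 3n$. Hence the left side of (\ref{eq:mirror}) is at least
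$$
(m+1)(m+2) + (N-1-2m)\rho = m^2 - m\rho + 2\rho^2 + 3(m-\rho) + 2.
$$
This gives (b). In this case the identity
$$
32(m^2 - m\rho + 2\rho^2) = 7(m+2\rho)^2 + (5m-6\rho)^2
$$
shows that $7(N+2)^2 \leq 64n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~{\sl\ref{thm:sep}~(2)}]
Take two tuples distinguished by some invariant. Invariants do not change under semisimplification, so that we may regard the tuples as nonisomorphic semisimple $\cF$-modules $U$ and $U'$. In the Grothendieck group we write
$$
[U]-[U'] = q\sum_i c_i[V_i] \qquad (c_i \in \mathbb{Z}).
$$
Here $q=1$ in characteristic zero. In characteristic $p$, we let $q$ be the largest power of $p$ dividing all the coefficients.

We apply Section~\ref{sec:gap} to those $V_i$ for which $c_i \ne 0$ in $F$, and to $\varphi = \sum_i c_i\tr_{V_i}$. Put $n' = \lfloor n/q \rfloor$. The positive and the negative parts of $\sum_i c_i[V_i]$ have the same dimension, which is at most $n'$. Thus $\nu \leq n'$ and $\sum_i n_i \leq 2n'$. Either $N+2 < 3n'$ or Proposition~\ref{prop:trace} applies with $n'$, and hence
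\begin{equation}\label{eq:N}
N \leq 8n'/\sqrt{7}-2.
\end{equation}

Let $w$ be a word of length $N$ with $\varphi(w) \ne 0$. Then
$$
\frac{\det_U(1+tw)}{\det_{U'}(1+tw)} = \bigl(1+\varphi(w)t+\cdots\bigr)^q = 1+\varphi(w)^qt^q+\cdots.
$$
Thus $\sigma_q(w)$ distinguishes $U$ and $U'$. Its degree is $qN \leq 8n/\sqrt{7}-2$.
\end{proof}

\begin{corollary}\sl
Two complex matrices $X$ and $X'$ of size $n \geq 3$ are unitarily similar if and only if $\tr w(X,X^*) = \tr w(X',X'^*)$ for all words $w$ of length at most $8n/\sqrt{7}-2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:sep}~(2), this condition implies the equality for all words. The latter is the criterion of Specht \cite{Sp}.
\end{proof}

\subsection{The boundary case}
To prove Theorem~\ref{thm:sep}~(3), we exclude the case (a) of Proposition~\ref{prop:trace}.

\begin{proposition}\label{prop:boundary}\sl
Let $A = \End(V_1) \times \End(V_2)$ with $n_1 = n_2 = n \geq 2$, and let $\varphi = \tr_{V_1}-\tr_{V_2}$. Assume that $N = 3n-2$, and that each linear combination of $x_1,\ldots,x_d$ has the same characteristic polynomial on $V_1$ and $V_2$. Then $h_n > n$.
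\end{proposition}

We use the following observation twice. Let $v$ be a nonzero vector in a right $\cF$-module, over $F$ or over $D$. Suppose that the span of the $vw$ with $|w| \leq i$ has dimension $i+1$ for all $i \leq c$. Then $v, vx, \ldots, vx^c$ are independent for a general $F$-linear combination $x$ of the letters. Indeed, the $x$ inducing zero between two given consecutive one-dimensional quotients form a proper subspace.

\begin{proof}
Suppose that $\rho = h_n \leq n$, and construct $E$ with $j=n$. The hypothesis of Proposition~\ref{prop:quotient} holds, since $\dim A = 2n^2$. All relations of $A$ of degree at most $n$ annihilate $E$. Hence Proposition~\ref{prop:curve} gives $n \leq R$, so that $R=n$. Lemma~\ref{lem:degree} now gives $\sum_i(|w_i|+|w'_i|) \geq n(n-1)$. Thus equality holds in (\ref{eq:short}), and $\dim E_i = i+1$ for $i < n$.

By the observation, there is a linear combination $x$ of the letters such that $1,x,\ldots,x^{n-1}$ are independent on $E$, and hence in $A$. Let $\chi$ be its common characteristic polynomial, and $t_0$ a root of $\chi$. Let $f \in L_{n-1}$ be the value at $x$ of the polynomial $\chi(t)/(t-t_0)$. Then $f \ne 0$. Each component of $f$ is the adjugate of the singular matrix $t_0-x$, and so has rank at most $1$.

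The chain $fL_0 \subset fL_1 \subset \cdots$ increases strictly until it reaches $fA$. If one component of $f$ were zero, we would have $fA = fL_{n-1} \subset L_{2n-2}$. This is impossible, because $\varphi(fA) \ne 0$. Thus $\dim fA = \dim Af = 2n$.

If $\dim fL_n = n+1$, the observation contradicts the Cayley--Hamilton theorem. Hence $\dim fL_n \geq n+2$. Similarly $\dim L_nf \geq n+2$, and therefore $L_{2n-2}f = Af$. The pairing $(fa,bf) \mapsto \varphi(fab)$ between $fA$ and $Af$ is well defined and nondegenerate. It follows that the matrix
$$
\bigl(\varphi(fww')\bigr)_{|w| \leq n,\ |w'| \leq 2n-2}
$$
has rank at least $n+2$.

On the other hand, we can repeat the proof of Lemma~\ref{lem:rank} over $F(t)$ with $t-x$ in place of $Y$. It shows that the matrix with entries $\varphi(\chi(t)(t-x)^{-1}ww')$ has rank at most $h_n \leq n$. These entries are polynomials in $t$, and at $t=t_0$ they give the matrix above. This is a contradiction.
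\end{proof}

\begin{proof}[Proof of Theorem~{\sl\ref{thm:sep}~(3)}]
In the proof of (2), suppose that all invariants of degree at most $3n-3$ agree on $U$ and $U'$. Then $qN \geq 3n-2$. Since $n' \leq 18$, the inequality (\ref{eq:N}) gives $N \leq 3n'-2$. Thus $q=1$ and $N = 3n-2$.

In the case (a) of Proposition~\ref{prop:trace}, the modules $U$ and $U'$ are irreducible and $h_n = n$. The coefficients of the characteristic polynomial of a linear combination are invariants of degree at most $n$, so that they agree. This contradicts Proposition~\ref{prop:boundary}.

In the case (b), we put $\rho = n-\delta$ with $\delta \geq 1$. Then $m = n+2\delta$, and the inequality becomes $n\delta \geq 8\delta^2+9\delta+2$. This forces $n \geq 19$.
\end{proof}

\begin{remark}
We expect that $\beta(n,d) = 3n-3$ for all $n \geq 3$ and $d \geq 2$ in characteristic zero, but we have not proved this for $n \geq 19$. The only obstacle is the case (b) of Proposition~\ref{prop:trace}. The possibility that $h_j$ falls below the trapezoid is also the only obstacle to the formula (\ref{eq:length}) for $k=1,2$.
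\end{remark}

\end{document}
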